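\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\renewcommand\epsilon{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\var}{var}

\title{Optimal Resistance Sparsifiers for All Markov Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every irreducible Markov chain on $n$ states, reversible or not, can be thinned to $O(n/\epsilon)$ of its transitions while keeping its stationary distribution exactly and all its commute times up to a factor $1\pm\epsilon$. Equivalently, every weighted Eulerian directed graph has a degree-preserving $(1+\epsilon)$-resistance sparsifier with $O(n/\epsilon)$ arcs. Dinitz, Krauthgamer and Wagner (2015) obtained size $\tilde O(n/\epsilon)$ for dense regular undirected expanders. Our bound is optimal throughout their range of $\epsilon$. In contrast, approximating all one-way hitting times within any fixed factor can require $\Omega(n^2)$ transitions.

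The proof rests on a structural property of Markov chains. After normalization, all $\binom n2$ point-to-point demands are combinations of only $O(n)$ fixed demands of at most unit energy, with coefficients of bounded $\ell_1$ norm.
\end{abstract}

\section{Introduction}

A sparsifier replaces a graph by a reweighted subgraph that has few edges and nearly the same behavior. How few edges suffice depends on the behavior to be kept. For the whole Laplacian quadratic form of an $n$-node undirected graph, at accuracy $1\pm\epsilon$, the answer is $\Theta(n/\epsilon^2)$~\cite{BSS12}.

Dinitz, Krauthgamer and Wagner~\cite{DKW15} discovered that effective resistances can be cheaper. Their main theorem concerns $D$-regular graphs with $D\ge\beta n$ and edge expansion at least $\gamma D$. For $\epsilon>n^{-0.99}$, it provides a subgraph with $\epsilon^{-1}n(\log n)^{O(1/\beta\gamma^2)}$ edges that preserves all resistances. They conjectured a bound of $\tilde O(n/\epsilon)$ for all undirected graphs, and Chu et al.~\cite{CGP18} proved it. Lau, Wang and Zhou~\cite{LWZ24} later reached $O(\epsilon^{-1}n\log^{3.5}n)$ for unweighted undirected graphs.

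One of the main reasons to study resistances is that they are normalized commute times. Commute times, however, are defined for every irreducible Markov chain, and undirected graphs describe only the reversible ones. The general form of the problem is therefore the following.

\begin{question}\label{q:main}
How many transitions are needed to preserve all commute times of an arbitrary Markov chain?
\end{question}

The recent Eulerian spectral sparsifiers of Peng, Sachdeva, Zhang and Zhao~\cite{PSZZ26} preserve normalized commute times with $O(n/\epsilon^2)$ transitions. We show that the answer to Question~\ref{q:main} is $\Theta(n/\epsilon)$, with no logarithmic factor and no dependence on the transition probabilities or the mixing time. Sections~\ref{sec:dict} and~\ref{sec:subspace} contain the two main ingredients, and Section~\ref{sec:resistance} combines them.

\subsection{Results and Techniques}

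An \emph{Eulerian graph} $G(V,E,w)$ is a strongly connected directed graph with positive weights, loops allowed, in which every node $u$ has equal weighted in-degree and out-degree $d_u$. Its \emph{Laplacian} is $L_G:=\mathrm{diag}(d)-A$, where $A$ is the weighted adjacency matrix. Connected undirected graphs are the case $A=A^T$.

The random walk on $G$ has stationary distribution $\pi=d/W$, where $W:=\sum_ud_u$. Every irreducible chain $P$ is such a walk: take $w_{uv}=\pi_uP_{uv}$. We write $T_G(u,v)$ for the expected time the walk needs to reach $v$ from $u$, and $\e_u$ for the standard basis vectors of $\R^V$.

\begin{definition}[Effective Resistance]
For $\chi\perp\one$ put $\norm{\chi}_G^2:=\chi^TL_G^+\chi$, where $L_G^+$ is the pseudo-inverse. The \emph{effective resistance} between $u$ and $v$ is $R_G(u,v):=\norm{\e_u-\e_v}_G^2$.
\end{definition}

This is the usual resistance when $G$ is undirected. In every case $T_G(u,v)+T_G(v,u)=W\cdot R_G(u,v)$; see \eqref{eq:hit} below.

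\begin{definition}[Resistance Sparsifier]
A \emph{$(1+\epsilon)$-resistance sparsifier} of $G$ is an Eulerian reweighted spanning subgraph $H$ such that
\begin{equation}\label{eq:def}
(1-\epsilon)R_H(u,v)\le R_G(u,v)\le(1+\epsilon)R_H(u,v)\qquad\text{for all }u,v\in V.
\end{equation}
\end{definition}

We can now state the main result. By ``efficiently'' we mean with polynomially many arithmetic operations and calls to convex programming, using randomness. We do not track numerical precision.

\begin{theorem}\label{thm:main}
For every $0<\epsilon<1$, every Eulerian graph $G$ on $n$ nodes has a $(1+\epsilon)$-resistance sparsifier $H$ with $O(n/\epsilon)$ arcs and the same weighted degrees as $G$. It can be found efficiently, and it is undirected if $G$ is. Moreover, with $\mathcal D:=\{\e_u-\e_v:u,v\in V\}\cup\{\pi-\e_v:v\in V\}$,
\begin{equation}\label{eq:bilinear}
\bigl|\chi^T(L_H^+-L_G^+)\chi'\bigr|\le\epsilon\norm{\chi}_G\norm{\chi'}_G\qquad\text{for all }\chi,\chi'\in\mathcal D.
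\end{equation}
\end{theorem}

Because the degrees are unchanged, so are $\pi$ and $W$, and hence commute times are preserved without rescaling. By \eqref{eq:bilinear} and \eqref{eq:hit}, the hitting times from stationarity and the maximum hitting time are also preserved within $1\pm O(\epsilon)$.

The size cannot be improved, even if $H$ may use new arcs and change the degrees. The complete graph does not witness this, since a directed Hamiltonian cycle with weights $n/2$ has exactly the same resistances. We use a counting argument instead.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and $n^{-0.99}\le\epsilon<1$. There is an undirected weighted graph $G$ on $n$ nodes such that every Eulerian graph $H$ on the same nodes satisfying \eqref{eq:def} has $\Omega(n/\epsilon)$ arcs.
\end{theorem}

The obvious strengthening of Theorem~\ref{thm:main} would preserve each of the two halves of a commute time separately. It fails badly.

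\begin{theorem}\label{thm:hitting}
For every $K\ge1$ and odd $n\ge3$, there is an undirected weighted graph on $n$ nodes such that every irreducible chain matching all its hitting times within a factor $K$ has at least $(n-1)^2/4$ transitions.
\end{theorem}

Both lower bounds are proved in the appendix. To prove Theorem~\ref{thm:main}, we repeatedly use partial coloring to delete a constant fraction of the $m$ remaining arcs, at the price of an error $O(n/m)$. Two obstacles stand in the way of this error bound.

First, there are $\binom n2$ resistances to control, and a union bound over them loses logarithmic factors. Our main structural result replaces the pairs by a dictionary of linear size.

\begin{theorem}\label{thm:dict}
For every Eulerian graph $G$ on $n$ nodes there are at most $9n$ vectors $\chi_i\perp\one$ with $\norm{\chi_i}_G\le1$, such that every $\e_u-\e_v$ can be written as $\sum_ic_i\chi_i$ with $\sum_i|c_i|=O\bigl(\sqrt{R_G(u,v)}\bigr)$.
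\end{theorem}

We derive it by showing that the commute-time metric of any Markov chain has Lipschitz partitions of unity, with an absolute constant, at every scale.

The second obstacle is specific to directed graphs. Reweighting an undirected edge changes a resistance, to first order, by a product of two potential \emph{differences} across the edge. Such differences are controlled by energy. For an arc, one of the factors is the \emph{value} of a potential. We bound these values by splitting the graph into short cycles and pieces that satisfy a Sobolev inequality. Unlike an expander decomposition, this costs only constant factors. The resulting fourth-moment bound is enough for partial coloring.

\subsection{Related Work}

Splitting the error of a pseudo-inverse into a first-order and a second-order term goes back to Jambulapati and Sidford~\cite{JS18} and Chu et al.~\cite{CGP18}. The latter also introduced reweighting along short cycles. Sparsification by partial coloring is due to Reis and Rothvoss~\cite{RR20}. It was combined with degree constraints in~\cite{JRT24} and applied to undirected resistances in~\cite{LWZ24}.

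Cohen et al.~\cite{CKP16,CKP17} developed the use of Eulerian Laplacians for Markov chains, including commute times, and introduced Eulerian spectral sparsifiers. The closest work on directed graphs is that of Jambulapati et al.~\cite{JSS24}. They construct graphical sketches for the Laplacian of an Eulerian graph, with polylogarithmic losses. It is plausible that these yield a version of Theorem~\ref{thm:main} with extra factors logarithmic in $n$ and the weight ratio.

We borrow from~\cite{JSS24} the idea of bounding variances through pieces of small resistance diameter. A version without logarithmic loss, which routes corrections over heavier edges, appears in~\cite{PSZZ26}. Part~(a) of our Theorem~\ref{thm:subspace} is a bound of that kind, and part~(b) is the additional estimate needed to pass from $1/\epsilon^2$ to $1/\epsilon$.

Alev et al.~\cite{AALO18} decomposed undirected graphs into parts of small resistance diameter. Our removal of sets with sublinear boundary follows their charging argument. Lipschitz partitions of unity and their relation to random partitions are familiar from the work of Lee and Naor~\cite{LN05}.

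\section{A Linear-Size Dictionary}\label{sec:dict}

This section proves Theorem~\ref{thm:dict} in three stages. We first assign to each node $u$ a distribution, varying slowly with $u$, on nodes from which $u$ is reached quickly. In a non-reversible chain the trip in the other direction may still be long, and the second stage repairs this. The third stage combines all scales.

\paragraph*{Notation and terminology.}
We omit the subscript $G$ when possible. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. The kernels of $L$ and $L^T$ are both spanned by $\one$, so $L^+$ inverts $L$ on $\one^\perp$. The matrix $U:=(L+L^T)/2$ is the Laplacian of a connected undirected graph. For an arc $e=(a,b)$ put $\nabla x(e):=x(b)-x(a)$. The \emph{energy} of $x\in\R^V$ is
\[
\En(x):=x^TLx=x^TUx=\tfrac12\sum_{e\in E}w_e\nabla x(e)^2 .
\]
For $\chi\perp\one$ we have
\begin{equation}\label{eq:energy}
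\norm{\chi}_G^2=\En(L^+\chi)=\En\bigl((L^+)^T\chi\bigr),
\end{equation}
so $\norm{\cdot}_G$ is a norm on $\one^\perp$. Let $h:=T/W$. Conditioning on the first step of the walk gives $Lh(\cdot,v)=\pi-\e_v$, where the coordinate at $v$ is forced by $\one^TL=0$. Therefore
\begin{equation}\label{eq:hit}
h(u,v)=(\e_u-\e_v)^TL^+(\pi-\e_v),\qquad h(u,v)+h(v,u)=R(u,v).
\end{equation}
Hitting times satisfy the triangle inequality. Hence $R$ is a metric, and $|h(x,u)-h(x,v)|\le R(u,v)$. Distances and diameters in this section refer to $R$.

The first two stages prove the following statement.

\begin{theorem}\label{thm:smooth}
There is an absolute constant $C_0$ such that for every Eulerian graph and every $r>0$ there are probability vectors $(\mu_u)_{u\in V}$ with the following properties. Each $\mu_u$ is supported within distance $r$ of $u$, and $\norm{\mu_u-\mu_v}_1\le C_0R(u,v)/r$ for all $u,v$.
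\end{theorem}

\subsection{The Killed Walk}

For $\lambda>0$ let $g=g_\lambda:=(L+\lambda I)^{-1}$. Consider the continuous-time walk that jumps from $a$ to $b$ at rate $w_{ab}$ and is killed at rate $\lambda$. Then $g(u,x)$ is the expected time it spends at $x$ when started at $u$. Since $L\one=L^T\one=0$, the matrix $\lambda g$ is doubly stochastic.

\begin{lemma}\label{lem:green}
For all $u,v,x$ we have $g(u,x)g(v,v)\ge g(u,v)g(v,x)$. Moreover, both $g(v,v)-g(u,v)$ and $g(v,v)-g(v,u)$ lie in $[0,R(u,v)]$.
\end{lemma}

\begin{proof}
Let $p$ be the probability that the killed walk from $u$ reaches $v$. The strong Markov property gives $g(u,v)=p\,g(v,v)$ and $g(u,x)\ge p\,g(v,x)$. This proves the first claim, and also $g(u,v)\le g(v,v)$.

Let $y:=(L^+)^T(\e_v-\e_u)$, so that $y(v)-y(u)=R(u,v)$. At any node other than $u$ and $v$, the value of $y$ is a weighted average of its values on the in-neighbors. By the maximum principle, $y\ge y(u)$ everywhere. The vector $f:=g\e_v$ satisfies $Lf=\e_v-\lambda f$, and $\lambda f$ is a probability vector. Hence
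\[
g(v,v)-g(u,v)=y^TLf=y(v)-y^T(\lambda f)\le R(u,v).
\]
Reversing all arcs transposes $g$ and leaves $R$ unchanged, which gives the claim for $g(v,u)$.
\end{proof}

We would like to use the location where the walk from $u$ is killed, choosing $\lambda$ so that $g_\lambda(u,u)\approx r$. Nearby nodes may call for very different values of $\lambda$, so we average over $\lambda$.

\begin{lemma}\label{lem:onesided}
For every $r>0$ there are probability vectors $(\nu_u)_{u\in V}$ such that, for all $u,v$,
\[
\sum_x\nu_u(x)h(x,u)\le3r\qquad\text{and}\qquad\norm{\nu_u-\nu_v}_1\le10R(u,v)/r.
\]
\end{lemma}

\begin{proof}
Let $a_u(\lambda):=g_\lambda(u,u)$. It is the largest entry of its column, so $1/(n\lambda)\le a_u\le1/\lambda$. Also $-a_u'=\sum_xg(u,x)g(x,u)>0$. Thus $a_u$ decreases from $\infty$ to $0$. Let $\varphi(t):=r^{-2}(r-|t-2r|)_+$, a probability density on $[r,3r]$, and define
\[
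k_u(\lambda,x):=-a_u'(\lambda)\,\lambda g_\lambda(u,x),\qquad
\nu_u(x):=\int_0^\infty\varphi(a_u(\lambda))\,k_u(\lambda,x)\,d\lambda .
\]
The substitution $t=a_u(\lambda)$ shows that $\nu_u$ is a mixture of the probability vectors $\lambda g_\lambda(u,\cdot)$ with $a_u(\lambda)\le3r$. Evaluating the identity $h(\cdot,u)=g\bigl(\pi-\e_u+\lambda h(\cdot,u)\bigr)$ at $u$ gives
\[
\sum_x\lambda g(u,x)h(x,u)=a_u-(g\pi)(u)\le a_u ,
\]
and the first claim follows.

For the second claim let $\eta:=R(u,v)/r$. We may assume $\eta\le1$. Fix $\lambda$ with $a_v(\lambda)\in[r,3r]$. By Lemma~\ref{lem:green}, both $g(u,v)$ and $g(v,u)$ are at least $(1-\eta)g(v,v)$, and consequently
\[
g(u,x)\ge(1-\eta)g(v,x),\qquad g(x,u)\ge(1-\eta)g(x,v)\qquad\text{for all }x.
\]
So $k_u\ge(1-\eta)^3k_v$. The same lemma puts both $a_u-g(u,v)$ and $a_v-g(u,v)$ in $[0,\eta r]$, so $|\varphi(a_u)-\varphi(a_v)|\le\eta/r$. Together these give
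\[
\varphi(a_v)k_v-\varphi(a_u)k_u\le\bigl(3\eta\,\varphi(a_v)+\eta/r\bigr)k_v .
\]
For all other $\lambda$ the left side is nonpositive. Summing over $x$ and substituting $t=a_v(\lambda)$ yields $\sum_x(\nu_v(x)-\nu_u(x))_+\le3\eta+2\eta$. The $\ell_1$ distance is twice this sum.
\end{proof}

\subsection{From Hitting Times to Commute Times}

The nodes that are reached quickly from $x$ can form a set of large diameter. The next lemma shows that this set is nevertheless arranged along a line.

\begin{lemma}\label{lem:line}
For every $x$ and $r>0$, the set $V_x:=\{u:h(x,u)\le6r\}$ has a partition $I_1,I_2,\dots$ into sets of diameter at most $73r$, such that $I_i$ and $I_j$ are at distance more than $r$ whenever $|i-j|\ge2$.
\end{lemma}

\begin{proof}
Given distinct $u,v\in V_x$, one of them, say $u$, is visited first by the walk from $x$ with probability at least $\frac12$. Then $h(x,v)\ge\frac12h(u,v)$, so $h(u,v)\le12r$. Orient the pair as $u\to v$. This defines a tournament on $V_x$, and we order $V_x$ by nonincreasing out-degree in it.

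If $u$ precedes $v$, then the tournament has a path of at most two arcs from $u$ to $v$. Otherwise $v$ would point to $u$ and to every out-neighbor of $u$, and would have the larger out-degree. So $h(u,v)\le24r$. It follows that whenever $u\le u'\le v'\le v$ in the order,
\begin{equation}\label{eq:interval}
R(u',v')\le h(u',v')+h(v',v)+h(v,u)+h(u,u')\le72r+R(u,v).
\end{equation}
Cut the order greedily into maximal intervals of diameter at most $73r$. Let $u\in I_i$ and $v\in I_j$ with $j\ge i+2$. The interval from $u$ to $v$ contains $I_{i+1}$ and the element following it, so its diameter exceeds $73r$. By \eqref{eq:interval}, $R(u,v)>r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
It suffices to obtain supports of radius $74r$ and then rescale $r$. For every $x$ and every part $I$ of the partition of $V_x$, put
\[
f_u(x,I):=\nu_u(x)\cdot\Bigl(1-\frac{h(x,u)}{6r}\Bigr)_+\cdot\Bigl(1-\frac{2\min_{z\in I}R(u,z)}{r}\Bigr)_+ .
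\]
If the second factor is nonzero then $u\in V_x$, so the third factor equals $1$ for some $I$. Hence $\norm{f_u}_1\ge1-3r/6r=\frac12$ by Lemma~\ref{lem:onesided}.

By Lemma~\ref{lem:line}, for given $u$ and $x$ the third factor is nonzero for at most two parts $I$. Let $\eta=R(u,v)/r$. Changing $u$ to $v$ in one factor at a time gives
\[
\norm{f_u-f_v}_1\le2\cdot10\eta+2\cdot\eta/6+4\cdot2\eta .
\]
So the probability vectors $f_u/\norm{f_u}_1$ and $f_v/\norm{f_v}_1$ are at $\ell_1$ distance $O(\eta)$. Map each pair $(x,I)$ to a fixed element of $I$, and let $\mu_u$ be the image of $f_u/\norm{f_u}_1$. This does not increase $\ell_1$ distances, and $\mu_u$ is supported within distance $r/2+73r$ of $u$.
\end{proof}

We record a consequence that will be used in Section~\ref{sec:subspace}.

\begin{corollary}\label{cor:partition}
For every $r>0$ there is a random partition of $V$ into sets of diameter at most $2r$ that separates each pair $u,v$ with probability at most $C_0R(u,v)/r$.
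\end{corollary}

\begin{proof}
We use correlated sampling~\cite{KT02}. Draw independent uniform pairs $(c,t)\in V\times[0,1]$, and assign each $u$ to the node $c$ of the first pair with $t<\mu_u(c)$. The first pair accepted by $u$ or $v$ is accepted by only one of them with probability $\norm{\mu_u-\mu_v}_1/\sum_c\max\{\mu_u(c),\mu_v(c)\}\le\norm{\mu_u-\mu_v}_1$.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:dict}}

We build nested nets $(V_j)_{j\in\mathbb Z}$. Let $V_j=V$ when $2^j$ is below the smallest distance. Otherwise let $V_j$ be a maximal subset of $V_{j-1}$ with pairwise distances greater than $2^j$. Give each $a\in V_{j-1}\setminus V_j$ a parent $a^+\in V_j$ with $R(a,a^+)\le2^j$. Following parents leads from any node $u$ to a node $u_j\in V_j$ with $R(u,u_j)\le2^{j+1}$.

Call $a\in V_j$ \emph{crowded at level $j$} if another node of $V_j$, its witness, is within distance $5\cdot2^j$. A crowded node that belongs to $V_{j+4}$ has its witness outside $V_{j+4}$, and two such nodes have different witnesses. So level $j$ has at most $2(|V_j|-|V_{j+4}|)$ crowded nodes, and the total over all levels is at most $8n$.

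Let $K$ be a large constant, and let $\mu^j_a$ be the vectors of Theorem~\ref{thm:smooth} for $r=K2^j$. The dictionary consists of
\[
2^{-j/2}(\e_a-\e_{a^+})\quad(a\in V_{j-1}\setminus V_j)
\qquad\text{and}\qquad
(K2^j)^{-1/2}(\e_a-\mu_a^j)\quad(a\text{ crowded at level }j).
\]
These are at most $9n$ vectors, and each has norm at most $1$ by convexity.

By linear programming duality, it remains to show that if $f\in\R^V$ satisfies $|f^T\chi_i|\le1$ for all $i$, then
\[
\Lambda:=\max_{u\ne v}\frac{|f(u)-f(v)|}{\sqrt{R(u,v)}}=O(1).
\]
Take a maximizing pair, choose $j$ with $2^{j-1}<R(u,v)\le2^j$, and let $a=u_j$ and $b=v_j$. Summing along parents, $|f(u)-f(a)|$ and $|f(v)-f(b)|$ are each at most $\sum_{i\le j}2^{i/2}\le4\cdot2^{j/2}$.

We have $R(a,b)\le5\cdot2^j$, so either $a=b$ or both are crowded at level $j$. In the latter case the supports of $\mu_a^j$ and $\mu_b^j$ together have diameter at most $(2K+5)2^j$, and so
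\[
|f(a)-f(b)|\le2\sqrt{K2^j}+|f^T(\mu_a^j-\mu_b^j)|\le2\sqrt{K2^j}+\frac{5C_0}{K}\cdot\Lambda\sqrt{(2K+5)2^j}.
\]
In both cases $\Lambda\le\sqrt2\,\bigl(8+2\sqrt K+5C_0\Lambda\sqrt{2K+5}/K\bigr)$. For a large enough constant $K$, the coefficient of $\Lambda$ on the right is at most $\frac12$. Hence $\Lambda=O(1)$. \qed

\section{A Subspace of Low-Error Reweightings}\label{sec:subspace}

Let $F$ be a set of $m$ arcs of $G$, none of them a loop, and put $\tau:=n/m$. A vector $s\in\R^F$ of relative weight changes perturbs the adjacency matrix by
\[
\Delta_s:=\sum_{e=(a,b)\in F}s_ew_e\,\e_a\e_b^T .
\]
Given a subspace $S\subseteq\R^F$, let $\sigma(y,x)$ be the largest value of $|y^T\Delta_sx|$ or $|x^T\Delta_sy|$ over unit vectors $s\in S$. Let $\phi_1,\dots,\phi_n$ be the columns of $U^{+/2}:=(U^+)^{1/2}$. Note that $\sum_k\En(\phi_k)=n-1$. Note also that $\sum_k(\phi_k(a)-\phi_k(b))^2=R_U(a,b)$, the resistance in the undirected graph with Laplacian $U$.

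\begin{theorem}\label{thm:subspace}
Suppose $\tau$ is below a sufficiently small absolute constant. Let $x_1,\dots,x_N\in\R^V$, where $N\le20n$, have energy at most $1$ each. There is a subspace $S\subseteq\R^F$ of dimension at least $m/100$ such that $\Delta_s$ has zero row and column sums for all $s\in S$, and
\begin{enumerate}
\item[(a)] $\sum_k\sigma(\phi_k,x)^2\lesssim\tau\,\En(x)$ for every $x\in\R^V$;
\item[(b)] $\sum_{i,k\le N}\min\{\rho_{ik},\rho_{ik}^2\}\lesssim m$, where $\rho_{ik}:=\sigma(x_i,x_k)^2/\tau^2$.
\end{enumerate}
\end{theorem}

The proof takes four steps. Throughout, $D:=\lceil\tau^{-1/2}\rceil$, which we may assume to be large.

\paragraph*{Step 1: The double cover and a heavy forest.}
The vectors $x_i$ and $\phi_k$ have total energy at most $21n$. By Markov's inequality, at least $m/2$ arcs $e\in F$ satisfy
\begin{equation}\label{eq:short}
w_e\Bigl(\sum_i\nabla x_i(e)^2+\sum_k\nabla\phi_k(e)^2\Bigr)\le84\tau .
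\end{equation}
View these arcs as the edges of a bipartite graph, the \emph{cover}, in which $(a,b)$ joins a left copy of $a$ to a right copy of $b$. A function on $V$ takes the same value on both copies of a node.

Suppose the flow that sends $s_ew_e$ from left to right along each edge $e$ is a circulation in the cover, and $s$ vanishes on the other arcs. Then $\Delta_s$ has zero row and column sums, and so
\begin{equation}\label{eq:parts}
y^T\Delta_sx=\sum_{e=(a,b)}s_ew_e\,y(a)\nabla x(e),\qquad
x^T\Delta_sy=-\sum_{e=(a,b)}s_ew_e\,y(b)\nabla x(e).
\end{equation}

Let $\mathcal T$ be a maximum-weight spanning forest of the cover, and let $F'$ be the set of its other edges. Then $|F'|\ge m/2-2n\ge m/3$. An edge $e\in F'$ has \emph{level} $j$ if $2^j\le w_e<2^{j+1}$. Let $\mathcal T_j$ be the subforest of edges with weight at least $2^j$. By maximality of $\mathcal T$, both ends of a level-$j$ edge lie in the same tree of $\mathcal T_j$.

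Give each $t\in\mathcal T_j$ the length $\ell_j(t):=(2^j/w_t)^{1/2}\le1$. For a fixed $t$ these lengths form a geometric sequence. Summing over the $j$ with $t\in\mathcal T_j$, we get
\begin{equation}\label{eq:lengths}
\sum_j\ell_j(t)\le4,\qquad\sum_j\min\{1,D\ell_j(t)\}\lesssim\log D .
\end{equation}

\paragraph*{Step 2: Grouping the ends of edges.}
For each $j$ and each tree of $\mathcal T_j$, take a tour that traverses every edge of the tree twice. List the ends (half-edges) of the level-$j$ edges in the order in which the tour first visits their vertices. Cut this list greedily into maximal \emph{groups}, subject to two conditions:
\begin{itemize}
\item a group has at most $D$ ends;
\item its \emph{stretch}, meaning the part of the tour from its first end to its last, has length at most $1/D$.
\end{itemize}
The \emph{anchor} $r_X$ of a group $X$ is the vertex of its first end. Let $\Gamma$ be the multigraph whose vertices are the groups of all levels, in which each $e\in F'$ joins the groups of its two ends. Its maximum degree is at most $D$, and each of its components lies in a single level.

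\begin{lemma}\label{lem:count}
At most $C_1m/D$ vertices of $\Gamma$ are incident to a non-loop edge, where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Such a vertex comes from a list with at least two groups. So, up to a factor $2$, it suffices to count the groups that are not last in their list. At most $2m/D$ of them have $D$ ends. For each of the others, the part of the tour from its first end to the first end of the next group is longer than $1/D$. The sum of $\min\{1,D\ell_j(t)\}$ along that part is thus at least $1$. These parts use disjoint steps of the tours, and $\mathcal T$ has fewer than $2n$ edges. By \eqref{eq:lengths} there are $O(n\log D)$ such groups, and $n\log D\lesssim m/D$.
\end{proof}

For a level-$j$ edge $e$, let $r_e$ and $r_e'$ be the anchors of the groups of its left and right ends. Let $\gamma_e$ be the walk that follows the first group's stretch from $r_e$ to the left end of $e$, crosses $e$, and follows the second group's stretch backwards to $r'_e$. Let $\var_e(x)$ be the sum of $|\nabla x|$ over the steps of $\gamma_e$, and put $q_e(x):=2^j\var_e(x)^2$.

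\begin{lemma}\label{lem:q}
For every $x$ we have $\sum_{e\in F'}q_e(x)\lesssim\En(x)$. For every $e\in F'$ we have $\sum_iq_e(x_i)+\sum_kq_e(\phi_k)\lesssim\tau$.
\end{lemma}

\begin{proof}
Let $P_e$ be the multiset of steps in the stretches of the two ends of $e$. Its total length is at most $2/D$. Since $2^{j/2}=\ell_j(t)\sqrt{w_t}$, Cauchy--Schwarz gives
\[
q_e(x)\le2w_e\nabla x(e)^2+\frac4D\sum_{t\in P_e}\ell_j(t)\,w_t\nabla x(t)^2 .
\]
Each stretch serves at most $D$ ends, and each $t$ occurs at most twice in the stretches of one level. Summing over $e$ and using \eqref{eq:lengths} proves the first claim. The second follows by summing over the vectors $x_i$ and $\phi_k$, since \eqref{eq:short} holds for every edge of the cover.
\end{proof}

\paragraph*{Step 3: Splitting $\Gamma$ into pieces.}
We extract edge-disjoint connected subgraphs of $\Gamma$, called \emph{pieces}, in three passes.

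By Lemma~\ref{lem:q}, a level-$j$ edge has $R_U(r_e,r'_e)\lesssim\tau2^{-j}$. In the first pass, for each level $j$, we apply Corollary~\ref{cor:partition} to $R_U$ with diameter bound $C_2\tau2^{-j}$, and delete the level-$j$ edges whose anchors are separated. For a large constant $C_2$ the expected number of deletions is at most $m/24$. Fix an outcome with at most $m/12$ deletions. From now on,
\begin{equation}\label{eq:diam}
2^jR_U(r_X,r_Y)\le C_2\tau\quad\text{for all }X,Y\text{ in the same level-$j$ component.}
\end{equation}

In the second pass we remove cycles of length at most $8$, including loops and pairs of parallel edges, for as long as any exist. Each removed cycle is a piece. What remains is simple and has girth more than $8$. By the Moore bound, any $z$ of its vertices span $O(z^{5/4})$ edges.

For the third pass let $\kappa>0$ be a small constant. A \emph{threshold set} of a component $B$ is a nonempty set of at most half its vertices that has the form $\{X\in B:x_i(r_X)>\theta\}$ or $\{X\in B:x_i(r_X)<\theta\}$. We want the edge boundary of every threshold set $Z$ to satisfy
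\begin{equation}\label{eq:iso}
|\partial Z|\ge
\begin{cases}
\kappa D|Z|&\text{if }|Z|\le D^3,\\
\kappa D^{7/4}|Z|^{3/4}&\text{if }|Z|>D^3.
\end{cases}
\end{equation}
While some component has a violating set $Z$, delete $\partial Z$. If $|Z|\le D^3$, delete the edges inside $Z$ as well. When no violation is left, each component that has an edge becomes a piece.

Charge the edges deleted for $Z$ evenly to the vertices of $Z$. A vertex is charged by a set with $|Z|\le D^3$ at most once, since it then becomes isolated, and this charge is at most $\kappa D+O(D^{3/4})$. A larger set charges at most $\kappa D(D^3/|Z|)^{1/4}$. The sizes of the successive sets containing a given vertex at least halve, so these charges sum to at most $7\kappa D$. By Lemma~\ref{lem:count}, the third pass deletes at most $(8\kappa+O(D^{-1/4}))C_1m\le m/12$ edges, for small $\kappa$ and large $D$.

The pieces therefore contain at least $m/6$ edges. On each piece, we can now control the values of $x_i$ by its differences.

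\begin{lemma}\label{lem:sobolev}
Let $B$ be a piece of level $j$, let $y$ be one of the $x_i$, and put $Q:=\sum_{e\in B}q_e(y)$. There are a number $c_B$ and nonnegative numbers $p_e'(y),p_e''(y)$, for $e\in B$, such that
\[
2^j(y(r_e)-c_B)^2\le p'_e(y)+p''_e(y),\qquad
\sum_{e\in B}p'_e(y)\lesssim Q,\qquad
\sum_{e\in B}p''_e(y)^2\lesssim\tau^2Q^2 .
\]
\end{lemma}

\begin{proof}
Let $c_B$ be a median of the values $y(r_X)$ over the vertices $X$ of $B$, and let $z(X):=2^{j/2}(y(r_X)-c_B)$. In this proof $\nabla$ denotes differences along the edges of $B$. We have $\sum_{e\in B}\nabla z(e)^2\le Q$. If $B$ is a short cycle, then $z^2\le8Q$ everywhere, and we take $p_e'=8Q$ and $p_e''=0$.

Otherwise $B$ satisfies \eqref{eq:iso}. Since $z^2=z_+^2+(-z)_+^2$, it suffices to treat $f:=z_+$; the other part is symmetric. Every nonempty set $\{f>\theta\}$ with $\theta\ge0$ is a threshold set. Let $\theta_0\ge0$ be smallest with $|\{f>\theta_0\}|\le D^3$, and write $f=f_1+f_2$ with $f_1:=(f-\theta_0)_+$ and $f_2:=\min\{f,\theta_0\}$. Both $|\nabla f_1|$ and $|\nabla f_2|$ are at most $|\nabla z|$.

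We use the coarea formula $\sum_e|\nabla\psi(e)|=\int_0^\infty|\partial\{\psi>\theta\}|\,d\theta$ for $\psi\ge0$. The superlevel sets of $f_1^2$ have at most $D^3$ vertices. By \eqref{eq:iso}, Cauchy--Schwarz and the degree bound,
\[
\kappa D\sum_Xf_1^2\le\sum_e|\nabla(f_1^2)|\le\sqrt Q\,\Bigl(2D\sum_Xf_1^2\Bigr)^{1/2},
\qquad\text{so}\qquad D\sum_Xf_1^2\lesssim Q .
\]
The nonempty superlevel sets of $f_2^3$ have more than $D^3$ vertices. Minkowski's inequality gives $\norm{f_2^3}_{4/3}\le\int_0^\infty|\{f_2^3>\theta\}|^{3/4}d\theta$, and therefore
\[
\kappa D^{7/4}\Bigl(\sum_Xf_2^4\Bigr)^{3/4}\le\sum_e|\nabla(f_2^3)|\le3\sqrt Q\,\Bigl(D\sum_Xf_2^4\Bigr)^{1/2},
\qquad\text{so}\qquad D\sum_Xf_2^4\lesssim\frac{Q^2}{D^4}\le\tau^2Q^2 .
\]
Take $p'_e=2f_1(X)^2$ and $p''_e=2f_2(X)^2$, where $X$ is the group of the left end of $e$. Each $X$ is used at most $D$ times, and the lemma follows.
\end{proof}

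\paragraph*{Step 4: The subspace.}
Direct every edge of $\Gamma$ from its left end to its right end. Choose numbers $s_e$ on the edges of the pieces so that $(s_ew_e)$ is a circulation on each piece separately. A short cycle contributes one dimension to the space of such choices. Any other piece contributes more than its number of edges minus its number of vertices, and these other pieces are vertex-disjoint. So the dimension is at least $m/48-C_1m/D\ge m/100$.

Now send $s_ew_e$ units of flow along each walk $\gamma_e$. The result is a circulation in the cover, with value $s_ew_e$ on each edge $e$ of a piece. For $t\in\mathcal T$ define $s_t$ so that $s_tw_t$ is its value on $t$, and set the remaining coordinates to $0$. Let $S$ be the space of all vectors $s\in\R^F$ obtained in this way. It has the required dimension, and by Step~1 the row and column sums of $\Delta_s$ vanish.

Expand the circulation in \eqref{eq:parts} into the walks $\gamma_e$. Up to sign, both $y^T\Delta_sx$ and $x^T\Delta_sy$ take the form
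\[
\sum_B\sum_{e\in B}s_ew_e\sum_{\text{steps }u\to v\text{ of }\gamma_e}y(u^*)\,\bigl(x(v)-x(u)\bigr),
\]
where $u^*$ is one of the two vertices of the step. For each piece $B$ we have $\sum_{e\in B}s_ew_e(x(r_e')-x(r_e))=0$. We may therefore subtract any constant $c_B$ from $y$ in the terms of $B$. Along $\gamma_e$ we have $|y-c_B|\le|y(r_e)-c_B|+\var_e(y)$. Write $p_e(y):=2^j(y(r_e)-c_B)^2$, where $j$ is the level of $e$. Since $w_e<2^{j+1}$, Cauchy--Schwarz gives, for every choice of the constants,
\begin{equation}\label{eq:sigma}
\sigma(y,x)^2\le8\sum_e\bigl(p_e(y)+q_e(y)\bigr)q_e(x).
\end{equation}
Here and below, $e$ ranges over the edges of the pieces.

To prove (a), fix one anchor in each piece $B$, and for $y=\phi_k$ let $c_B$ be the value of $\phi_k$ at that anchor. By \eqref{eq:diam}, $\sum_kp_e(\phi_k)\le C_2\tau$ for every $e$. Now sum \eqref{eq:sigma} over $k$ and apply both parts of Lemma~\ref{lem:q}.

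To prove (b), take the constants from Lemma~\ref{lem:sobolev}. Then $\sigma(x_i,x_k)^2\le8(\alpha_{ik}+\beta_{ik})$, where
\[
\alpha_{ik}:=\sum_e\bigl(p_e'(x_i)+q_e(x_i)\bigr)q_e(x_k),\qquad
\beta_{ik}:=\sum_ep''_e(x_i)\,q_e(x_k).
\]
By Lemma~\ref{lem:q}, $\sum_eq_e(x_i)\lesssim1$ for each $i$, and $\sum_kq_e(x_k)\lesssim\tau$ for each $e$. Summing Lemma~\ref{lem:sobolev} over the pieces gives $\sum_ep'_e(x_i)\lesssim1$ and $\sum_ep''_e(x_i)^2\lesssim\tau^2$. Consequently $\sum_{i,k}\alpha_{ik}\lesssim n\tau=m\tau^2$, and by Cauchy--Schwarz
\[
\sum_{i,k}\beta_{ik}^2\le\sum_{i,k}\Bigl(\sum_eq_e(x_k)\Bigr)\Bigl(\sum_ep''_e(x_i)^2q_e(x_k)\Bigr)\lesssim n\tau^3=m\tau^4 .
\]
Finally, for nonnegative numbers, $\rho\le a+b$ implies $\min\{\rho,\rho^2\}\le2a+4b^2$. Applying this with $a=8\alpha_{ik}/\tau^2$ and $b=8\beta_{ik}/\tau^2$ proves (b) and completes the proof of Theorem~\ref{thm:subspace}. \qed

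\section{Resistance Sparsification}\label{sec:resistance}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:dict} and~\ref{thm:subspace} together with three known facts about the standard Gaussian measure $\gamma$ on $\R^m$. A set $K$ is \emph{symmetric} if $K=-K$.

\begin{theorem}[Royen~\cite{Roy14}]\label{thm:royen}
If $K,K'\subseteq\R^m$ are closed, convex and symmetric, then $\gamma(K\cap K')\ge\gamma(K)\gamma(K')$.
\end{theorem}

\begin{theorem}[Jambulapati, Reis and Tian~\cite{JRT24}, building on~\cite{RR20}]\label{thm:jrt}
There is an absolute constant $C$ with the following property. If $m\ge n$ and $A_1,\dots,A_m$ are positive semidefinite $n\times n$ matrices with $\sum_eA_e\preceq I$, then
\[
\gamma\Bigl(\Bigl\{z:\Bigl\|\sum_ez_eA_e\Bigr\|_{\mathrm{op}}\le C\sqrt{n/m}\Bigr\}\Bigr)\ge e^{-Cm}.
\]
\end{theorem}

\begin{theorem}[Reis and Rothvoss~{\cite[Theorem 6]{RR23}}]\label{thm:rr}
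For all $\alpha,\beta>0$ there is a constant $C$ with the following property. Let $K\subseteq\R^m$ be convex and symmetric with $\gamma(K)\ge e^{-\alpha m}$, and let $S$ be a subspace of dimension at least $\beta m$. Then some $s\in CK\cap S\cap[-1,1]^m$ has at least $\beta m/2$ coordinates equal to $\pm1$. Given a separation oracle for $K$, it can be found in randomized polynomial time.
\end{theorem}

Let $F$ be the set of non-loop arcs of $G$. If $G$ is undirected and we wish to keep it so, let $F$ contain only one arc from each opposite pair, and give the other arc the same weight at all times. Call $m=|F|$ the \emph{size} of $G$. The next lemma performs one round of sparsification.

\begin{lemma}\label{lem:round}
Suppose $\tau=n/m$ is below a sufficiently small absolute constant. Then $G$ has an Eulerian reweighted spanning subgraph $G'$, with the same degrees and size at most $(1-\frac1{400})m$, such that
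\[
\bigl|\chi^T(L_{G'}^+-L_G^+)\chi'\bigr|\lesssim\tau\norm{\chi}_G\norm{\chi'}_G\qquad\text{for all }\chi,\chi'\in\mathcal D.
\]
\end{lemma}

\begin{proof}
Add the $n$ normalized vectors $(\pi-\e_v)/\norm{\pi-\e_v}_G$ to the dictionary of Theorem~\ref{thm:dict}. This gives at most $10n$ vectors $\chi_i$. By bilinearity it suffices to make $|\chi_i^T(L_{G'}^+-L^+)\chi_k|\lesssim\tau$ for all $i,k$.

Put $x_i:=L^+\chi_i$ and $y_i:=(L^+)^T\chi_i$. By \eqref{eq:energy} these are at most $20n$ vectors of energy at most $1$. Apply Theorem~\ref{thm:subspace} to all of them, and let $\Pi$ be the orthogonal projection onto the resulting subspace $S$.

In the directed case let $M_s:=\Delta_s$, and let $U_e:=\frac12w_e(\e_a-\e_b)(\e_a-\e_b)^T$ for $e=(a,b)\in F$. In the undirected case let $M_s:=\Delta_s+\Delta_s^T$ and double $U_e$. Either way $\sum_eU_e=U$. For $s\in S\cap[-1,1]^F$, the weights $(1+s_e)w_e$ define a graph with the same in-degrees and out-degrees as $G$. Its Laplacian is $L_s=L-M_s$, and the symmetric part of $L_s$ is $U+\sum_es_eU_e$.

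Let $C$ be a large constant. Let $K$ be the set of all $z\in\R^F$ such that, with $M=M_{\Pi z}$,
\begin{enumerate}
\item[(i)] $|y_i^TMx_k|\le\tau$ for all $i,k$;
\item[(ii)] $\norm{U^{+/2}Mx_i}_2^2\le C\tau$ and $\norm{U^{+/2}M^Ty_i}_2^2\le C\tau$ for all $i$;
\item[(iii)] $\norm{\sum_ez_eU^{+/2}U_eU^{+/2}}_{\mathrm{op}}\le C\sqrt\tau$.
\end{enumerate}
Each single constraint defines a closed, convex, symmetric set. If $z$ is a standard Gaussian vector, then $y^TMx$ is a centered Gaussian with variance at most $4\sigma(y,x)^2$.

A centered Gaussian $\xi$ with variance at most $4\rho$ satisfies $\Pr[|\xi|\le1]\ge\exp(-O(\min\{\rho,\rho^2\}))$. For $\rho\le1$ this follows from $\Pr[|\xi|>1]\le e^{-1/(8\rho)}$, and for $\rho\ge1$ from $\Pr[|\xi|\le1]=\Omega(\rho^{-1/2})$. So by Theorem~\ref{thm:subspace}(b), the product of the measures of the constraints in (i) is $e^{-O(m)}$.

We have $\norm{U^{+/2}Mx}_2^2=\sum_k(\phi_k^TMx)^2$, and likewise for $M^T$. By Theorem~\ref{thm:subspace}(a) and Markov's inequality, each of the at most $20n$ constraints in (ii) has measure at least $\frac12$. Constraint (iii) has measure $e^{-O(m)}$ by Theorem~\ref{thm:jrt}. Theorem~\ref{thm:royen} now gives $\gamma(K)\ge e^{-O(m)}$.

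By Theorem~\ref{thm:rr}, there is $s\in S\cap[-1,1]^F$ that satisfies (i)--(iii) up to constant factors and has at least $m/200$ coordinates equal to $\pm1$. After replacing $s$ by $-s$ if necessary, at least $m/400$ of them equal $-1$. Let $G'$ have the weights $(1+s_e)w_e$, so that its size and degrees are as claimed. Since $\tau$ is small, (iii) gives $x^TL_sx\ge\frac12x^TUx$ for all $x$. In particular $G'$ is weakly connected. As its in-degrees equal its out-degrees, it is strongly connected.

For $\zeta'\perp\one$ and $x=L_s^+\zeta'$ we have $\frac12\norm{U^{1/2}x}_2^2\le x^T\zeta'\le\norm{U^{1/2}x}_2\norm{U^{+/2}\zeta'}_2$. It follows that
\begin{equation}\label{eq:inverse}
|\zeta^TL_s^+\zeta'|\le2\norm{U^{+/2}\zeta}_2\norm{U^{+/2}\zeta'}_2\qquad\text{for all }\zeta,\zeta'\perp\one .
\end{equation}
Applying the resolvent identity twice on $\one^\perp$ gives $L_s^+-L^+=L^+M_sL^++L^+M_sL_s^+M_sL^+$. Thus
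\[
\chi_i^T(L_s^+-L^+)\chi_k=y_i^TM_sx_k+(M_s^Ty_i)^TL_s^+(M_sx_k).
\]
The first term is $O(\tau)$ by (i). The second is $O(\tau)$ by (ii) and \eqref{eq:inverse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be a large constant. Starting from $G_0=G$, apply Lemma~\ref{lem:round} to obtain $G_{t+1}$ from $G_t$ for as long as the size $m_t$ of $G_t$ exceeds $Cn/\epsilon$. The final graph $H$ has $O(n/\epsilon)$ arcs, including at most $n$ loops. The degrees never change, so neither do $\pi$ and $\mathcal D$.

Round $t$ has relative error $\delta_t\lesssim n/m_t$. The sizes decrease geometrically, so $\sum_t\delta_t\le\epsilon/4$ when $C$ is large. Taking $\chi=\chi'$ shows that $\norm{\chi}_{G_t}^2\le e^{\epsilon/4}\norm{\chi}_G^2\le2\norm{\chi}_G^2$ for all $t$ and all $\chi\in\mathcal D$. Adding the errors of all rounds then proves \eqref{eq:bilinear}, with $\epsilon/2$ in place of $\epsilon$. In particular $|R_H-R_G|\le\frac\epsilon2R_G\le\epsilon R_H$ for every pair, which is \eqref{eq:def}.

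It remains to check efficiency. There are $O(\log n)$ rounds, and in each only polynomially many scales and levels are used. The conditions of Theorem~\ref{thm:smooth} form a linear program of polynomial size, and that theorem shows it is feasible. Section~\ref{sec:subspace} needs only a spanning forest, random partitions, short cycles, and a search through the polynomially many threshold sets. Finally, the explicit constraints (i)--(iii) provide a separation oracle for $K$.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:hitting} leave one intermediate question open. We do not know whether $O(n/\epsilon)$ arcs can preserve every hitting time $T(u,v)$ up to an additive error of $\epsilon$ times the commute time between $u$ and $v$.

\appendix

\section{Appendix: Omitted Proofs}

Both lower bounds compare a large family of graphs with the number of distinguishable sparse graphs. We use Warren's theorem~\cite{War68}, in the form that allows zero signs~\cite{PR93}. It implies that $q$ real polynomials of degree at most $n$ in at most $m$ variables realize at most $(Cnq)^m$ sign patterns, for an absolute constant $C$.

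\begin{lemma}\label{lem:warren}
Fix $q$ tests, each of the form $R_H(u,v)>\theta$ or $T_H(u,v)>\theta$. As $H$ ranges over all Eulerian graphs on $V$ with at most $m$ arcs, the vector of outcomes takes at most $(Cn^3q)^m$ values.
\end{lemma}

\begin{proof}
There are at most $n^{2m}$ choices for the arc set. Fix one, and regard the weights as variables. Let $L_v$ be $L_H$ with row and column $v$ removed. It is a nonsingular M-matrix, so $\det L_v>0$. For $u\ne v$ we have $R_H(u,v)=(L_v^{-1}\e_u)(u)$ and $T_H(u,v)=(L_v^{-1}d)(u)$, with coordinate $v$ omitted. By Cramer's rule, each test is decided by the sign of a polynomial of degree at most $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Strong connectivity requires $n$ arcs, so we may assume $\epsilon\le1/200$. Put $d:=\lfloor1/(100\epsilon)\rfloor$ and $k:=\lfloor n/(d+1)\rfloor$, and note that $k\ge n^{0.01}$. Fix $d+1$ disjoint sets of $k$ nodes, and let $V'$ be their union. Join every two of these sets by an arbitrary perfect matching with weights $1/d$, and give each node outside $V'$ a loop of weight $1$. The adjacency matrix $B$ so obtained is symmetric and stochastic. The number of choices for it is
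\[
(k!)^{\binom{d+1}2}=\exp\bigl(\Omega(nd\log n)\bigr).
\]

Let $G$ have adjacency matrix $\frac18B+\frac7{8n}\one\one^T$. On $\one^\perp$ we have $L_G^+=\sum_{t\ge0}8^{-t}B^t$. For $t\ge1$, the entries of $B^t$ indexed by $V'$ lie in $[0,1/d]$. Hence, for distinct $u,v\in V'$,
\[
\Bigl|R_G(u,v)-2+\tfrac14B_{uv}\Bigr|\le\frac2d\sum_{t\ge2}8^{-t}=\frac1{28d}.
\]
If $H$ satisfies \eqref{eq:def}, then $|R_H(u,v)-R_G(u,v)|\le3\epsilon\le0.03/d$. So $R_H(u,v)>2-\frac1{8d}$ holds exactly when $B_{uv}=0$, and at most $n^2$ fixed tests on $H$ determine $B$. If every $G$ in the family admits such an $H$ with at most $m$ arcs, Lemma~\ref{lem:warren} gives $(Cn^5)^m\ge\exp(\Omega(nd\log n))$. Thus $m=\Omega(n/\epsilon)$. \qed

\subsection{Proof of Theorem~\ref{thm:hitting}}

Write $n=2k+1$, let $b:=8K^2$, and let $Q$ be a large integer. Take a path $v_0,\dots,v_k$ with unit weights and a loop of weight $\Lambda$ at $v_k$. Join each of the other $k$ nodes $u$ to each $v_j$ by an edge of weight $\eta p_{uj}$, where
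\[
p_{u0}=1,\qquad p_{uj}=b^{-(jQ+t_{uj})}\quad\text{with}\quad t_{uj}\in\{0,\dots,Q-1\}\quad(1\le j\le k).
\]
The choices of the $t_{uj}$ give $Q^{k^2}$ graphs. In all of them $p_{u,j+1}\le p_{uj}/8$.

Fix $i<k$. The Laplacian does not depend on $\Lambda$. As $\Lambda\to\infty$, we have $\pi\to\e_{v_k}$ and $W/\Lambda\to1$. By \eqref{eq:hit}, $T(u,v_i)/\Lambda$ therefore tends to the voltage at $u$ when a unit current flows from $v_k$ to the grounded node $v_i$. If next $\eta\to0$, the voltage at $v_j$ tends to $(j-i)_+$, and the voltage at $u$ tends to
\[
\frac{\sum_jp_{uj}(j-i)_+}{\sum_jp_{uj}}\in\Bigl[\tfrac78\,p_{u,i+1},\ \tfrac{64}{49}\,p_{u,i+1}\Bigr].
\]
The family is finite, so we can fix $\eta$ and $\Lambda$ such that, in every member, $T(u,v_{j-1})$ is within a factor $2$ of $\Lambda p_{uj}$ for all $u$ and $1\le j\le k$.

Since $b>(2K)^2$, a factor-$K$ approximation of $T(u,v_{j-1})$ determines $t_{uj}$ through at most $Q$ fixed tests. Recall that every irreducible chain is the walk on an Eulerian graph with one arc per transition. If every member of the family is approximated by a chain with at most $m$ transitions, then Lemma~\ref{lem:warren} gives $Q^{k^2}\le(Cn^3k^2Q)^m$. For $Q$ large in terms of $n$, this forces $m\ge k^2=(n-1)^2/4$. \qed

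\end{document}
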